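# The minimax loss of auctions learned from samples, from MHR to regular bidders

Claude

*Autonomous unpublished manuscript*

## Abstract

A seller faces $n$ independent, non-identical bidders with unknown $\lambda$-regular values and has $m$ samples from each. We determine the worst-case fraction of the optimal single-item revenue that she must lose, up to an absolute constant, for all $n$, $m$ and $\lambda\in[0,1]$. The upper bound holds in every downward-closed environment.

For each fixed $0<\lambda<1$, the sample complexity of a $(1-\varepsilon)$-optimal auction is $\Theta(n\varepsilon^{-3/2})$. For continuous monotone hazard rate (MHR) distributions, we close the gap between $n\varepsilon^{-3/2}$ and $n\varepsilon^{-2}$ left by Guo, Huang and Zhang. We also show that for MHR bidders a number of samples independent of $n$ suffices. For regular distributions the answer is $\Theta(n\varepsilon^{-3})$, with no logarithms.

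## 1. Introduction

Kleer, van Leeuwaarden and Noordenbos [KLN] study pricing from samples for one $\lambda$-regular buyer, with the buyer's mean value as benchmark. They note that sharp results are harder to obtain against the optimal revenue, and they ask about multiple buyers. We treat any number of buyers against the optimal revenue. This is the problem posed by Cole and Roughgarden [CR].

### Model

Consider a distribution on an interval of $[0,\infty)$, with a density $f$ that is positive in the interior. Write $S(p)=\Pr(V\ge p)$. The distribution is **$\lambda$-regular** if $f/S^{1+\lambda}$ is nondecreasing on that interval. Put $\alpha=1-\lambda$. These are the $\alpha$-strongly regular distributions of [CR]. The classes grow with $\lambda$, from MHR at $\lambda=0$ to regular at $\lambda=1$.

An **environment** $\mathcal E$ is a downward-closed family of feasible sets of winners in $[n]$, containing all singletons. A **strategy** maps $m$ independent samples from each bidder's distribution to a truthful auction. Truthful means dominant-strategy incentive compatible and individually rational, and randomisation is allowed.

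Let Rev be the strategy's expected revenue, over the samples and fresh independent values. Let OPT be the supremum of the revenues of truthful auctions that know the distributions. Define
$$L(\mathcal E,m,\lambda)=\inf_{\text{strategies}}\ \sup_{F_1,\dots,F_n\ \lambda\text{-regular}}\Big(1-\frac{\mathrm{Rev}}{\mathrm{OPT}}\Big).$$

### Result

Set
$$\nu=\min(n,m),\qquad \delta=(\nu/m)^{1/3},\qquad \kappa=\lambda+\frac1{\ln(e\nu)},\qquad \rho=\frac{\delta^2}{\alpha+\delta}.$$

**Theorem.** There are absolute constants $c,C>0$ such that, for all $n,m\ge1$ and $\lambda\in[0,1]$:

1. $L(\mathcal E,m,\lambda)\le C\kappa\rho$ for every environment $\mathcal E$.
2. $L(\mathcal E,m,\lambda)\ge c\kappa\rho$ for the single-item environment.

To solve for $m$, put $\varepsilon'=\varepsilon/(\lambda+1/\ln(en))$. When $\varepsilon'$ is below an absolute constant, the number of samples per bidder needed for loss $\varepsilon$ is
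$$\Theta\!\left(\frac{n}{\big(\varepsilon'(\alpha+\varepsilon')\big)^{3/2}}\right).$$

### Previous results

The table lists the best explicit multi-bidder bounds known to me. In the last row, lower bounds refer to the worst environment.

| Setting | Previous lower bound | Previous upper bound | This paper |
|---|---|---|---|
| MHR, one item | $\tilde\Omega(n\varepsilon^{-3/2})$ [GHZ, App. E] | $\tilde O(n\varepsilon^{-2})$ [GHZ] | $\Theta\big(n(\varepsilon\ln(en))^{-3/2}\big)$ |
| Fixed $0<\lambda<1$, one item | $\tilde\Omega(n\varepsilon^{-3/2})$, from MHR | $\tilde O(n\varepsilon^{-3})$, from regular | $\Theta(n\varepsilon^{-3/2})$ |
| Regular, one item | $\Omega(n\varepsilon^{-3})$ [GHZ] | $\tilde O(n\varepsilon^{-3})$ [GHZ] | $\Theta(n\varepsilon^{-3})$ |
| Regular, downward-closed | $\Omega(n\varepsilon^{-3})$ [GHZ] | $\tilde O(n^2\varepsilon^{-4})$ [DHP] | $\Theta(n\varepsilon^{-3})$ |

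The often-quoted MHR lower bound $\tilde\Omega(n\varepsilon^{-2})$ of [GHZ] uses *discrete* MHR distributions, which lie outside the model of [CR] and [KLN]. For one buyer, Huang, Mansour and Roughgarden [HMR] established the exponents $3/2$ and $3$, building on [DRY]. Jin, Tang, Wang and Zhang [JTWZ] recently removed the logarithms for one buyer.

The theorem also covers $m<n$. For MHR bidders it gives
$$\sup_{n,\mathcal E}L(\mathcal E,m,0)=\Theta(1/\ln(em)).$$
Thus **$e^{O(1/\varepsilon)}$ samples per bidder suffice, however many MHR bidders there are**. The near-linear lower bounds of [CR, GHZ] concern $\varepsilon$ that is small relative to $1/\ln n$. For every fixed $\lambda>0$ and small fixed $\varepsilon$, linearly many samples are necessary.

There is a consequence for the personalised-pricing benchmark of [KLN], which is the expected optimal welfare. A $\lambda$-regular buyer's monopoly revenue is at least $(1-\lambda)^{1/\lambda}$ times her mean value [CRao, Lemma 9]. Apply this to each bidder conditioned on exceeding her VCG threshold, which preserves $\lambda$-regularity. It follows that our auction earns at least a fraction $(1-\lambda)^{1/\lambda}(1-C\kappa\rho)$ of that benchmark in every environment.

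Our guarantees are in expectation, as in [CR] and [KLN]. Markov's inequality gives them with any fixed confidence. We do not obtain the logarithmic dependence on the failure probability proved in [GHZ].

### Method

We insert each bid into that bidder's own sample and then compute its empirical virtual value. Exchangeability gives an exact formula for the resulting score. A hybrid argument then reduces the whole auction to one-buyer pricing with a production cost. Errors of order $m^{-1/2}$ cancel in this reduction, which lets us go below $\varepsilon^{-2}$.

Several ingredients have precedents. Inserting the test point is the idea behind Venn–Abers prediction [VP], and the resulting threshold resembles the strategic price of [LSZ]. Guarding against the top few samples comes from [DRY, CR]. Quadratic decay of revenue near the optimal price is used in [HMR], and reverse martingales in [JTWZ]. Our lower bound follows the template of [CR, GHZ].

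We write $x\lesssim y$ for $x\le Cy$ with $C$ absolute. Formulas at $\lambda=0$ are read as limits.

## 2. The auction and a reduction to one bidder

### Scores

Fix an integer **guard** $k\in[1,m]$, to be chosen in Section 5. Consider one bidder with bid $b$. Sort her samples together with $b$ as $y_1\ge\dots\ge y_{m+1}$, placing $b$ after any equal samples. Let $r$ be the least concave majorant of the points
$$(0,0)\quad\text{and}\quad(j,jy_j),\qquad k\le j\le m+1.$$
Put $z_j=(r(j)-r(j-1))_+$. Her **score** $Z(b)$ is $z_j$, where $j$ is the rank of $b$. Write $Z=Z(V)$ for a fresh value $V$.

Fix a cost $\tau\ge0$. Let $N(p)$ be the number of samples that are at least $p$, and define
$$H=\max\{(p-\tau)_+N(p):N(p)\ge k\}.$$
Let $H^+$ be the same quantity for the $m+1$ points consisting of the samples and $V$. Concavity of $r$ gives $\sum_j(z_j-\tau)_+=H^+$. The rank of $V$ is uniform and independent of the sorted list, so
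$$\mathbb E(Z-\tau)_+=\frac{\mathbb EH^+}{m+1}.\tag{1}$$

**Lemma 1.** $Z(b)>\tau$ if and only if some $p\le b$ satisfies $N(p)\ge k-1$ and $(p-\tau)(N(p)+1)>H$.

*Proof.* Give rank $j\ge k$ the value $j(y_j-\tau)$, and give rank $0$ the value $0$. Let $J$ be the smallest maximiser. Then $Z(b)>\tau$ exactly when $J\ge\operatorname{rank}(b)$.

If such a $p$ exists, rank $N(p)+1$ has value greater than $H$. Every rank smaller than $\operatorname{rank}(b)$ has value at most $H$. Hence $J\ge\operatorname{rank}(b)$.

Conversely, suppose $J\ge\operatorname{rank}(b)$. Then $p=y_J$ lies in $(\tau,b]$, and maximality gives $J=N(p)+1$. It remains to show that the value of $J$ exceeds $H$. This is clear if $H=0$. Otherwise let the sample $p'>\tau$ attain $H$. If $p'\le b$, rank $N(p')+1$ has value greater than $H$. If $p'>b$, rank $N(p')<J$ has value $H$ and is not a maximiser. ∎

Thus $Z(b)$ is nondecreasing in $b$. Let $\hat p=\inf\{b:Z(b)>\tau\}\in[\tau,\infty]$. If $\hat p=\infty$ then $H=0$. Otherwise, since $N$ is nonincreasing,
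$$N(\hat p)\ge k-1,\qquad(\hat p-\tau)(N(\hat p)+1)\ge H.\tag{2}$$

### The auction

Choose a feasible set of maximum total score, breaking ties by a fixed order on sets. Remove bidders whose score is zero. Charge each winner her threshold bid. The allocation is monotone, so the auction is truthful [M].

For $z\in\mathbb R_+^n$ let $W(z)=\max_{I\in\mathcal E}\sum_{i\in I}z_i$. Separating the sets that contain $i$ gives
$$W(z)=W(0,z_{-i})+(z_i-\tau_i)_+,\qquad 0\le\tau_i\le W(0,z_{-i}),\tag{3}$$
where $\tau_i$ depends only on $z_{-i}$. In the auction, $\tau_i$ is therefore independent of bidder $i$'s samples and value.

A positive score is one of finitely many nonzero linear forms in the samples and the bid. So for fixed $\tau>0$, almost surely only finitely many bids have score exactly $\tau$. Given $\tau_i=\tau\ge 0$, bidder $i$ thus almost surely wins exactly when $Z_i>\tau$, and she then pays $\hat p$.

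### The reduction

For one bidder define
$$\pi(p)=(p-\tau)_+S(p),\qquad \Pi=\sup_p\pi(p),\qquad R=\sup_p pS(p),$$
with $\pi(\infty)=0$. Also define
$$A(\tau)=\Pi-\mathbb E(Z-\tau)_+,\qquad B(\tau)=\mathbb E(Z-\tau)_+-\mathbb E\pi(\hat p),\qquad G(\tau)=\mathbb E[Z\,\mathbf 1_{Z>\tau}].$$
Her expected payment at threshold $\tau$ is $\mathbb E\pi(\hat p)+\tau\Pr(Z>\tau)=G(\tau)-B(\tau)$.

**Proposition 2.** Suppose that every bidder has $\mathbb EZ<\infty$ and, for all $\tau\ge0$,
$$A(\tau)\le\eta\,\frac{\tau+R}{n},\qquad B(\tau)\le\eta\Big(G(\tau)+\frac{\tau+R}{n}\Big).\tag{4}$$
Then $\mathrm{Rev}\ge(1-5\eta)\,\mathrm{OPT}$.

*Proof.* We may assume $\eta\le1/5$. Let $\varphi_i=V_i-S_i(V_i)/f_i(V_i)$ be the true virtual value. Let $\ell_i=\lim_{p\to\infty}pS_i(p)$, which is finite and can be nonzero only when $\lambda=1$.

On the support, $pS_i(p)=\ell_i+\mathbb E[\varphi_i\mathbf 1_{V_i\ge p}]$. Virtual values are nondecreasing, so
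$$\Pi_i(\tau)=\ell_i+\mathbb E(\varphi_i-\tau)_+.$$
Given the other bids, a truthful auction earns from bidder $i$ at most what a random posted price with the same allocation rule earns [M]. Hence $\mathrm{OPT}\le h_0$, where
$$h_i=\mathbb E\,W\big(Z_1,\dots,Z_i,(\varphi_{i+1})_+,\dots,(\varphi_n)_+\big)+\sum_{j>i}\ell_j.$$

By (3) and independence, $h_{i-1}-h_i=\mathbb EA_i(\tau)$, where $\tau$ is the threshold set by the other coordinates of this hybrid. We have $\mathbb E\tau\le h_{i-1}$ and $R_i=\ell_i+\mathbb E(\varphi_i)_+\le h_{i-1}$. So $h_i\ge(1-2\eta/n)h_{i-1}$, and therefore
$$h_n\ge(1-2\eta)\,\mathrm{OPT}.$$

Now let $\tau_i$ be the thresholds in the actual auction. Then $h_n=\sum_i\mathbb EG_i(\tau_i)$, $\mathbb E\tau_i\le h_n$ and $R_i\le\mathrm{OPT}$. Thus
$$h_n-\mathrm{Rev}=\sum_i\mathbb EB_i(\tau_i)\le\eta(2h_n+\mathrm{OPT}).$$
It follows that $\mathrm{Rev}\ge((1-2\eta)^2-\eta)\,\mathrm{OPT}\ge(1-5\eta)\,\mathrm{OPT}$. ∎

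It remains to prove (4) with $\eta\lesssim\kappa\rho$. If $\Pi=0$, then $V\le\tau$ almost surely and $A=B=0$. In Sections 3–5 we therefore fix one bidder and a cost $\tau$ with $\Pi>0$.

## 3. The profit curve

Let $v(s)$ be the price with sale probability $s\in(0,1]$, with $v(1)$ the bottom of the support. Put $\psi(s)=(s^{-\lambda}-1)/\lambda$.

On the support, $\psi(S(p))$ has derivative $f/S^{1+\lambda}$ and so is convex. Hence $v(s)$ is a concave function of $\psi(s)$, and $v(s)=O(1+\psi(s))$. In particular $R<\infty$.

If $\alpha>0$, then $sv(s)\to0$ as $s\to0$, so $\pi$ has a maximiser $v(q)$. In that case we write
$$w=v(q)-\tau=\Pi/q,\qquad u=mq.$$

**Lemma 3.** Let $\alpha>0$. For a price $p$, put $x=S(p)/q$.

- (a) $\pi(p)\le\Pi\,\big(1-\alpha(1-\sqrt x)^2\big)_+$.
- (b) $\pi(p)\le\Pi\,x^{1-\mu}/\mu$ for every positive $\mu\in[\lambda,1]$.
- (c) $\alpha w\le2\tau+4\Pi$.
- (d) If $\kappa\le1/12$ and $q\le\nu^{-1/3}$, then $w\le6\kappa\tau$.
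- (e) If $\alpha\ge1/2$ and $\mathbb E\pi(\hat p)\ge\Pi/2$, then $\Pr(Z>\tau)\ge q/16$.

*Proof.* We have $v(s)\le\tau+\Pi/s$, with equality at $s=q$. As a function of $\psi(s)$, the right side has derivative $wq^\lambda$ there. The left side is concave in $\psi(s)$, so it lies below this tangent, even when $q=1$. That is,
$$v(s)-\tau\le w\big(1+\psi(s/q)\big).\tag{5}$$

Weighted AM–GM gives
$$x^\alpha\le(\lambda+\alpha\sqrt x)^2=\lambda+\alpha x-\alpha\lambda(1-\sqrt x)^2.$$
With $x=s/q$, inequality (5) therefore yields
$$s(v(s)-\tau)\le\Pi\,\frac{x^\alpha-\alpha x}{\lambda}\le\Pi\big(1-\alpha(1-\sqrt x)^2\big).\tag{6}$$
This proves (a). Part (b) follows from (5), because $\psi(x)$ is nondecreasing in $\lambda$.

For (c), take $s=1$ in (6) and use $v(1)\ge0$. This gives $\alpha w(1-\sqrt q)^2\le\tau+\Pi$. Now use $1\le2(1-\sqrt q)^2+2q$.

For (d), take $s=1$ in (5) to get $w(1-q^\lambda)/\lambda\le\tau+w$. Since $1/(1-e^{-y})\le1+1/y$ and $\ln\nu\ge11$,
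$$w\le\Big(\lambda+\frac1{\ln(1/q)}\Big)(\tau+w)\le4\kappa(\tau+w)\le4\kappa\tau+\frac w3.$$

For (e), part (b) with $\mu=1/2$ and Jensen's inequality give $\Pi/2\le2\Pi\sqrt{\mathbb ES(\hat p)/q}$. Finally, $\mathbb ES(\hat p)=\Pr(Z>\tau)$. ∎

## 4. Estimates for one bidder

Apply $S$ to the samples and sort the results as $U_1<\dots<U_m$. These are uniform order statistics. Put
$$\Lambda(s)=\frac{\#\{j:U_j\le s\}}{ms},\qquad Y(s)=\Lambda(s)+\frac1{ms}.$$
When a price $p$ is under discussion we write $s=S(p)$, so that $N(p)+1=msY(s)$.

The process $\Lambda(s)$ is a martingale as $s$ decreases, with $\Lambda(1)=1$. Doob's inequality and binomial moments give, for $0<a\le b\le1$,
$$\mathbb E\sup_{a\le s\le b}|\Lambda(s)-\Lambda(b)|^2\le\frac4m\Big(\frac1a-\frac1b\Big),\tag{7}$$
$$\mathbb E\sup_{s\ge a}|\Lambda(s)-1|^4\lesssim(ma)^{-2}\qquad\text{if }ma\ge1.\tag{8}$$

For the rest of this section assume $6\le k\le m$.

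### The cost of the guard

Define $A^*=\max\{A(\tau),\ \Pi-\mathbb EH/m\}$.

**Lemma 4.** We have $A^*\le(\tau+R)k/m$. If $\alpha>0$, we also have $A^*\le\Pi\min\{k/u,(k/u)^2\}$.

*Proof.* By (1), $A(\tau)$ is the quantity $\Pi-\mathbb EH/m$ with $m+1$ in place of $m$. So it suffices to bound $\Pi-\mathbb EH/m$.

Put $g(s)=s(v(s)-\tau)$. Fix $s$, let $\sigma=\max(s,U_k)$, and define
$$X=\begin{cases}\Lambda(s),&U_k\le s,\\ (k-1)/(mU_k),&U_k>s.\end{cases}$$
The two cases contribute $\Pr(\mathrm{Bin}(m-1,s)\ge k-1)$ and $\Pr(\mathrm{Bin}(m-1,s)\le k-2)$ to $\mathbb EX$. Hence $\mathbb EX=1$.

The price $v(\sigma)$ sells to at least $k$ samples, so $H/m\ge g(\sigma)_+X$.

By regularity, $t\mapsto tv(t)$ is concave. It is also nonnegative, so $\sigma v(\sigma)\ge(1-\sigma)sv(s)$. Thus $g(s)-g(\sigma)\le(\tau+R)\sigma$. On the event $\sigma>s$ we have $\sigma X\le k/m$. Therefore
$$\mathbb EH/m\ge g(s)-(\tau+R)k/m.$$
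Taking the supremum over $s$ proves the first claim.

For the second, take $s=q$. Then
$$\Pi-\mathbb EH/m\le\Pi\,\mathbb E[X\mathbf 1_{U_k>q}]\le\Pi\,\frac ku\Pr(U_k>q).$$
Markov's inequality gives $\Pr(U_k>q)\le\min(1,k/u)$. ∎

### The cost of overfitting

Define
$$T=\sup_{p\ge0:\ N(p)\ge k-1}\Big\{\pi(p)(Y(s)-1)-\tfrac12(\Pi-\pi(p))\Big\}.$$
Every price in this supremum satisfies
$$\frac{(p-\tau)_+(N(p)+1)}m=\pi(p)Y(s)\le\Pi+T-\tfrac12(\Pi-\pi(p)).$$
This has two consequences. First, $H^+/(m+1)\le\Pi+T$. Second, by (2),
$$H/m\le\Pi+T-\tfrac12(\Pi-\pi(\hat p)).$$
When $\hat p=\infty$, this last inequality follows by using $p=0$ and $H=0$. Taking expectations gives
$$\mathbb E(Z-\tau)_+\le\Pi+\mathbb ET,\qquad \Pi-\mathbb E\pi(\hat p)\le2\,\mathbb ET+2A^*,\qquad B\le3\,\mathbb ET+2A^*.\tag{9}$$

**Lemma 5.**

- (i) $\mathbb ET\lesssim\Pi k^{-1/2}$.
- (ii) If $\alpha>0$, then $\mathbb ET\lesssim\Pi(\alpha^{-1/3}u^{-2/3}+\alpha^{-3}k^{-2})$.
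- (iii) If $\alpha\ge1/2$, then $\mathbb ET\lesssim\Pi u^{-2/3}$.

*Proof.* **Step 1: a global bound.** Let
$$K=\sup_{N(p)\ge k-1}\frac{\pi(p)}\Pi(Y(s)-1)_+,\qquad K_0=\sup_{s\ge U_{k-1}}(Y(s)-1)_+.$$
Then $T\le\Pi K\le\Pi K_0$.

Set $U_{m+1}=1$ and $M_j=(j-1)/(mU_j)$. The ratios $U_j/U_{j+1}$ are independent, with distribution functions $t^j$. So for $j\ge2$, $M_j$ is a mean-one martingale as $j$ decreases.

Write $U_j=\Gamma_j/\Gamma_{m+1}$, where the $\Gamma_j$ are partial sums of independent standard exponentials. Since $\Gamma_{m+1}$ is independent of $U_j$, we have $M_j=\mathbb E[(j-1)/\Gamma_j\mid U_j]$. For $j\ge5$, Jensen's inequality gives
$$\mathbb E(M_j-1)^4\le\mathbb E\Big(\frac{j-1}{\Gamma_j}-1\Big)^4=\frac{3(j+5)}{(j-2)(j-3)(j-4)}.$$
Now $K_0=\max_{k-1\le j\le m}\big(\frac{j+1}{j-1}M_j-1\big)_+$. Doob's inequality gives $\mathbb EK_0^4\lesssim k^{-2}$, which proves (i).

**Step 2: localisation.** We show that if $\alpha^2u\ge1$, then
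$$\mathbb ET\lesssim\Pi\big(\alpha^{-1/3}u^{-2/3}+\alpha^{-3}\,\mathbb EK^4\big).\tag{10}$$

Let $\xi=\Lambda(q)-1$, so that $\mathbb E\xi=0$ and $\mathbb E\xi^4\lesssim u^{-2}$. For a price $p$ put $t=|s/q-1|$ and $\Delta=1-\pi(p)/\Pi\in[0,1]$. Lemma 3(a) gives $\Delta\ge\alpha\min(t,\frac12)^2/5$. The variable $T/\Pi-\xi$ is the supremum of
$$Q(p)=(1-\Delta)(Y(s)-1)-\Delta/2-\xi.$$

If $t>1/2$, then
$$Q(p)\le(K+|\xi|-\alpha/40)_+\lesssim\alpha^{-3}(K^4+\xi^4).$$

If $t\le1/2$, then
$$\begin{aligned}Q(p)&=(1-\Delta)(Y(s)-\Lambda(q))-\Delta(\tfrac12+\xi)\\&\le\frac2u+(|\xi|-\tfrac14)_++\Big[|\Lambda(s)-\Lambda(q)|-\frac{\alpha t^2}{20}\Big].\end{aligned}$$
Let $\omega(y)$ be the supremum of $|\Lambda(s)-\Lambda(q)|$ over $s\le1$ with $t\le\min(y,\frac12)$. By (7), $\mathbb E\omega(y)^2\lesssim y/u$. Put $t_l=2^l(\alpha^2u)^{-1/3}$. The square bracket is at most
$$\omega(t_0)+\sum_{l\ge0}\big(\omega(2t_l)-\alpha t_l^2/20\big)_+.$$
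Since $(x-y)_+\le x^2/y$ for $y>0$, the expectation of this is
$$\lesssim\sqrt{t_0/u}+\sum_{l\ge0}\frac1{\alpha ut_l}\lesssim\alpha^{-1/3}u^{-2/3}.$$

Apart from the $K^4$ term, the remaining terms have expectation $\lesssim u^{-1}+\alpha^{-3}u^{-2}$. This is $\lesssim\alpha^{-1/3}u^{-2/3}$ when $\alpha^2u\ge1$. So (10) holds.

**Step 3: proof of (ii).** If $\alpha^2u\ge1$, use (10) and $\mathbb EK^4\lesssim k^{-2}$. Otherwise $\alpha<\alpha^{-1/3}u^{-2/3}$, and (i) suffices because $k^{-1/2}\le\alpha+\alpha^{-3}k^{-2}$.

**Step 4: proof of (iii).** If $u<4$, use (i). Otherwise (10) applies. Put $s_1=\sqrt u/m$. For $s\le s_1$, Lemma 3(b) gives $\pi(p)/\Pi\le2u^{-1/4}$. Hence
$$K\le2u^{-1/4}K_0+u^{-1/2}+\sup_{s\ge s_1}|\Lambda(s)-1|.$$
By (8), $\mathbb EK^4\lesssim1/u$. Substituting in (10) finishes the proof. ∎

## 5. Proof of the upper bound

### 5.1 The case $m\ge n$

Take
$$k=\lceil\rho m/n\rceil+5.$$
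Since $\rho m/n=1/(\delta(\alpha+\delta))\ge1/2$, we have $k/m\le13\rho/n$. Also $\rho\le1$. If $k>m$, then $n<13$ and $\rho>1/13$, so $\kappa\rho$ is bounded below and there is nothing to prove. Assume $k\le m$.

Inequality (9) and Lemma 5(i), at $\tau=0$, show that $\mathbb EZ<\infty$. Lemma 4 gives
$$A^*\lesssim\rho\,\frac{\tau+R}n,\qquad\Pi\le G+A\lesssim G+\frac{\tau+R}n.\tag{11}$$

**Suppose $\kappa>1/12$.** It suffices to prove (4) with $\eta\lesssim\rho$. By (9) and (11), this follows from
$$\mathbb ET\lesssim\rho(\Pi+\tau/n).\tag{12}$$

If $\alpha\le\delta$, then $k\ge1/(2\delta^2)$ and $\rho\ge\delta/2$. Lemma 5(i) gives (12).

If $\alpha>\delta$, then $k\ge1/(2\alpha\delta)$ and $\rho\ge\delta^2/(2\alpha)$. So $\alpha^{-3}k^{-2}\le8\rho$. Moreover,
$$\Pi\alpha^{-1/3}u^{-2/3}=\frac{\delta^2}\alpha\,\Pi^{1/3}\Big(\frac{\alpha w}n\Big)^{2/3}\le2\rho\Big(\Pi+\frac{\alpha w}n\Big).$$
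Lemmas 5(ii) and 3(c) give (12).

**Suppose $\kappa\le1/12$.** Then $\alpha\ge1/2$, $\delta^2\le2\rho$ and $n^{-1/3}\lesssim\kappa$.

If $q>n^{-1/3}$, Lemmas 4 and 5(iii) give
$$A^*\le R\Big(\frac{13\rho}{nq}\Big)^2\lesssim\kappa\rho\frac Rn,\qquad\mathbb ET\lesssim\Pi\delta^2n^{-4/9}\lesssim\kappa\rho\,\Pi.$$
Together with (9) and (11), this proves (4) with $\eta\lesssim\kappa\rho$.

If $q\le n^{-1/3}$, then $w\le6\kappa\tau$ by Lemma 3(d). Lemmas 4 and 5(iii) now give
$$A^*\le\frac{wk}m\lesssim\kappa\rho\frac\tau n,\qquad\mathbb ET\lesssim w\delta^2q^{1/3}n^{-2/3}\lesssim\kappa\rho\,\tau\Big(q+\frac1n\Big).$$
It remains to show $\tau q\lesssim G+\tau/n$. Let $C_1$ be a large absolute constant. The claim is immediate if $nq<C_1$. Otherwise $u\ge C_1$ and $k/u\le13/C_1$. Then (9) and Lemmas 4 and 5(iii) give $\mathbb E\pi(\hat p)\ge\Pi/2$. By Lemma 3(e), $\tau q\le16\tau\Pr(Z>\tau)\le16G$.

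### 5.2 The case $m<n$

Here $\nu=m$ and $\rho\ge1/2$, so we may assume $\kappa\le1/12$. Take $k=1$.

The empirical profit of the fixed price $v(q)$ has mean $\Pi$. So (1) gives $A\le0$, and hence $\Pi\le G$. We show that $B\lesssim\kappa G$, which proves (4).

First, $H^+\le\sum_j(y_j-\tau)_+$. Using (5) and $\lambda\le1/2$,
$$B\le\mathbb E(Z-\tau)_+\le\mathbb E(V-\tau)_+\le\Pi\int_0^4(2x^{-1/2}-1)\,dx=4\Pi.\tag{13}$$
In particular $\mathbb EZ<\infty$.

Next let $D=\sup_p(p-\tau)_+|N(p)/m-S(p)|$. Split the sale probabilities into $[q,1]$ and the intervals $[2^{-l-1}q,2^{-l}q]$ for $l\ge0$. Lemma 3(b) with $\mu=1/4$, together with (7), gives
$$\mathbb ED\lesssim\Pi\sum_{l\ge0}2^{-3l/4}(2^{-l}u)^{-1/2}\lesssim\Pi u^{-1/2}.$$
The same bound for $m+1$ points, with (1), gives $\mathbb E(Z-\tau)_+-\Pi\lesssim\Pi u^{-1/2}$.

Let $y$ be the largest sample. Lemma 1 gives $\hat p\le\max(\tau,y)$. The jump of $N$ at $y$ shows that $(y-\tau)_+/m\le2D$. So by (2),
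$$\pi(\hat p)\ge H/m-3D\ge\Pi-4D.$$
Consequently
$$\Pi-\mathbb E\pi(\hat p)\lesssim\Pi u^{-1/2},\qquad B\lesssim\Pi u^{-1/2}.\tag{14}$$

If $q>m^{-1/3}$, then (14) gives $B\lesssim m^{-1/3}\Pi\lesssim\kappa G$.

If $q\le m^{-1/3}$, then (13) and Lemma 3(d) give $B\le24\kappa\tau q$. Since $G\ge\tau\Pr(Z>\tau)$, it suffices to show $q\lesssim\Pr(Z>\tau)$.

- If $u$ exceeds a large absolute constant, this follows from (14) and Lemma 3(e).
- Otherwise put $s=\min(q,1/(2m))$, so that $q\lesssim s$. With probability $s(1-s)^m\ge s/2$, the value $V$ exceeds $v(s)$ and no sample does. Since $v(s)>\tau$, we then have $V>\hat p$, and so $Z>\tau$.

Proposition 2 now proves part 1 of the theorem in all cases. ∎

## 6. Proof of the lower bound

We prove the following statement. If $1\le\nu\le n$ and $\delta=(\nu/m)^{1/3}\le\alpha$, then every single-item strategy has worst-case loss $\gtrsim\kappa\delta^2/\alpha$.

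This implies part 2 of the theorem. Keep $\nu$ fixed, and replace $m$ by $8m$ and $\alpha$ by $\max(\alpha,\delta/2)$. Both changes can only help the seller. The new value of $\delta$ is $\delta/2$, and the new value of $\lambda$ is at least $\lambda/2$. The statement then gives loss $\gtrsim\kappa\delta^2/(\alpha+\delta)$ in the original parameters.

### Two distributions

Let $c_0\le1/12$ be a small absolute constant, and set
$$\beta=\frac{c_0\delta}\alpha,\quad\gamma=12\alpha\beta,\quad\tau=\frac{\nu^\lambda-1}\lambda,\quad w=\frac{\nu^\lambda}\alpha,\quad q=\frac{\alpha^{1/\lambda}}\nu,$$
$$p^*=\tau+w,\qquad d=\beta w,\qquad a=p^*-2d.$$
Then $\beta\le1/12$, $\gamma\le1$ and $\alpha/e\le\nu q\le\min(\alpha,1/e)$.

The base distribution $S_*(x)=(1+\lambda x)^{-1/\lambda}$ has virtual value $\alpha x-1$. Since $1+\lambda p^*=w$, at $p^*$ it has virtual value $\tau$, sale probability $q$ and density $f_*(p^*)=q/w$.

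Define two nondecreasing functions on $[0,\infty)$:
$$r_0(x)=\begin{cases}1,&x<a+d,\\1+2\gamma,&x\ge a+d,\end{cases}\qquad r_1(x)=\begin{cases}1,&x<a,\\1+\gamma,&a\le x<a+2d,\\1+2\gamma,&x\ge a+2d.\end{cases}$$
Put $\Phi_j(x)=\int_0^xr_j$, and let $F_j$ have survival function $S_j=S_*\circ\Phi_j$. Its generalised hazard rate $f_j/S_j^{1+\lambda}$ is $r_j$, so $F_j$ is $\lambda$-regular. The two densities agree outside $[a,a+2d]$.

**Virtual values.** The virtual value of $F_j$ is $\varphi_j(x)=x-(1+\lambda\Phi_j(x))/r_j(x)$. Below $a$, both are at most $\tau-2\alpha d$. On $J=[a,a+d)$, using $1+\lambda a\ge w/2$,
$$\varphi_0\le\tau-\alpha d,\qquad\varphi_1\ge\tau-2\alpha d+\frac{(1+\lambda a)\gamma}{1+\gamma}\ge\tau+\alpha d.\tag{15}$$

**Closeness.** We have $f_j=r_j\cdot(f_*\circ\Phi_j)$, and $|(\ln f_*)'|\le4/w$ on $[a,\infty)$. On $[a,a+2d]$ we have $|\Phi_j-p^*|\le2d$ and $|\Phi_1-\Phi_0|\le\gamma d$. So on this interval
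$$\frac q{2w}\le f_j\le\frac{6q}w,\qquad|\ln(f_1/f_0)|\le2\gamma.\tag{16}$$
It follows that
$$\mathrm{KL}(F_1\|F_0)\le\chi^2(F_1\|F_0)\lesssim\gamma^2\beta q\lesssim\frac{\alpha^3\beta^3}\nu=\frac{c_0^3}m.$$
By Pinsker's inequality, we can fix $c_0$ so that the laws of $m$ samples from $F_0$ and from $F_1$ have total variation distance at most $1/2$.

**Tails.** Bernoulli's inequality gives
$$S_j(a)=q(1-2\lambda\beta)^{-1/\lambda}\le\frac q{1-2\beta}\le\frac1{2\nu}.\tag{17}$$

### The instance

Call $n'=\max(1,\nu-1)$ of the bidders *active*. Active bidder $i$ has distribution $F_{\theta_i}$, where the $\theta_i$ are independent fair bits. The other bidders are uniform on $[\tau,\tau+\alpha d/2]$. They are MHR, and their virtual values lie within $\alpha d/2$ of $\tau$. If there are no other bidders, then $n=1$ and $\tau=0$.

Since $S_j\le S_*$, every active bidder satisfies
$$\mathbb E(\varphi-\tau)_+=\sup_p(p-\tau)S_j(p)\le qw.$$
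Also $\tau\le\nu^\lambda\min(1/\lambda,\ln\nu)$. So for every $\theta$,
$$\mathrm{OPT}\le\tau+\alpha d/2+\nu qw\le\tau+2\nu^\lambda\le6\nu^\lambda/\kappa.\tag{18}$$

Fix a strategy. By Myerson's theorem, $\mathrm{OPT}-\mathrm{Rev}$ is at least the expected shortfall of the chosen virtual value from the best available one, where not selling counts as $0$. This shortfall is always nonnegative.

For active $i$, let $E_i$ be the event that $V_i\in J$ and all other active values are below $a$. These events are disjoint. On $E_i$, the best alternative to serving $i$ has virtual value within $\alpha d/2$ of $\tau$. Let $x_i$ be the probability of serving $i$, as a function of all samples and values. By (15), the shortfall on $E_i$ is at least
$$\frac{\alpha d}2\,x_i\quad\text{if }\theta_i=0,\qquad\frac{\alpha d}2\,(1-x_i)\quad\text{if }\theta_i=1.$$

Fix $\theta_{-i}$, and compare the two joint laws of all samples and values for $\theta_i=0$ and $\theta_i=1$. The integral over $E_i$ of the smaller density is at least
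$$\frac12\cdot\frac{\beta q}2\cdot\frac12.$$
The three factors come from bidder $i$'s samples, from her value by (16), and from the other active values by (17). Averaged over $\theta_i$, the expected shortfall on $E_i$ is therefore at least $\alpha d\beta q/32$.

Sum over the active bidders, using $n'\ge\nu/2$, $\alpha d=\beta\nu^\lambda$ and $\nu q\ge\alpha/e$. This gives
$$\mathbb E_\theta[\mathrm{OPT}-\mathrm{Rev}]\gtrsim\alpha\beta^2\nu^\lambda\gtrsim\nu^\lambda\delta^2/\alpha.$$
By (18), some $\theta$ has relative loss $\gtrsim\kappa\delta^2/\alpha$. This completes the proof of the theorem. ∎
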